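\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\bigskip}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\bra}[1]{\left\langle#1\right\rangle}
\newcommand{\Iso}{\operatorname{Iso}}
\numberwithin{equation}{section}

\begin{document}

\title{Asymptotic almost periodicity of all solutions of the focusing NLS equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long-time behavior of all solutions of the focusing cubic nonlinear Schr\"odinger equation on the circle. For every initial datum in $L^2$ there are almost periodic solutions $q_\pm$, with the same Zakharov--Shabat spectrum, such that $q(t)-q_\pm(t)=O(|t|^{-1})$ in $H^1$ as $t\to\pm\infty$. No smallness, genericity or finite-gap hypothesis is made. The solution is itself almost periodic exactly when an explicit condition holds at the finitely many nonreal multiple eigenvalues. For smooth data the results extend to every flow of the focusing hierarchy. They also show that every smooth closed vortex filament is asymptotically almost periodic up to a uniform translation. The proof uses local Toeplitz operators to split the evolution into a rotation on a compact torus and a commuting flow that is linear on a finite-dimensional Grassmannian.
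\end{abstract}

\section{Introduction}

We study the focusing cubic nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tq=-\frac12\partial_x^2q-|q|^2q,\qquad x\in\mathbb T=\mathbb R/\pi\mathbb Z .
\end{equation}
Other periods reduce to this one by scaling. By Bourgain \cite{B93}, \eqref{nls} defines a global flow on $L^2=L^2(\mathbb T;\mathbb C)$ which is continuous in the initial datum and preserves smoothness. We prove that on every isospectral set this flow is a product
\[
q(t)=T_{t\beta}S_tq_0
\]
of two commuting flows. The first is a rotation on a product of circles. Every orbit of the second converges as $t\to\pm\infty$.

McKean and Trubowitz \cite{MT} proved that smooth spatially periodic solutions of KdV are almost periodic in time. Global Birkhoff coordinates give the same result for the defocusing NLS on the circle \cite{GK}. Deift \cite{Deift} asked how far this persists beyond periodic data. For the defocusing NLS, Fillman, Li, Luki\'c, and Zhou \cite{FLLZ} and Zhang \cite{Z1} found spectral conditions under which it does. Counterexamples were given in \cite{CKV} for KdV and in \cite{Z2} for the defocusing NLS.

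For the focusing equation the difficulty appears already with periodic data. The Lax operator is not self-adjoint, its eigenvalues can collide off the real axis, and almost periodicity fails: the Akhmediev breather \cite{AK} emerges from a plane wave and returns to one. To our knowledge, no counterpart of the McKean--Trubowitz theorem covering all data has been available, even in the smooth category. We show that a transient of this kind, on an almost periodic background, is the only way in which almost periodicity can fail.

For $q\in L^2$ put
\[
U=-izJ+P(q),\qquad J=\operatorname{diag}(1,-1),\qquad
P(q)=\begin{pmatrix}0&q\\-\overline q&0\end{pmatrix}.
\]
Let $Y_q(x,z)$ solve $\partial_xY=UY$ with $Y(0,z)=I$, and set
\[
M_q(x,z)=Y_q(x+\pi,z)Y_q(x,z)^{-1},\qquad \Delta_q(z)=\tfrac12\operatorname{tr}M_q(x,z).
\]
The isospectral set is $\Iso(q_0)=\{q\in L^2:\Delta_q=\Delta_{q_0}\}$. We call the zeros of $1-\Delta^2$ the \emph{roots}; they are the periodic and antiperiodic eigenvalues. They are symmetric about $\mathbb R$, and only finitely many of them are both nonreal and multiple. Each root of odd multiplicity is joined to its conjugate by a cut, chosen in Section~2. Off the cuts we define
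\[
R_q(x,z)=\frac{i\bigl(M_q(x,z)-\Delta(z)I\bigr)}{\sqrt{1-\Delta(z)^2}},
\]
with the branch of the square root that behaves like $\sin\pi z$ at infinity.

The relations $\partial_x\widehat R=[U,\widehat R]$ and $\widehat R^2=I$ determine a formal series $\widehat R=J+\sum_{r\ge1}R_rz^{-r}$. To a real polynomial $p(z)=\sum p_rz^r$ corresponds the equation of the focusing hierarchy
\begin{equation}\label{hier}
\partial_tq=\mathcal X_p(q):=-2\sum_rp_r(R_{r+1})_{12}.
\end{equation}
It is equivalent to $\partial_tU-\partial_xV+[U,V]=0$, where $V$ is the polynomial part of $-ip\widehat R$. The choice $p=z^2$ gives \eqref{nls}, and $p=z^3$ gives the focusing mKdV equation $\partial_tq=-\frac14q_{xxx}-\frac32|q|^2q_x$.

Lemma~\ref{l3} constructs from $p$ and $\Delta$ a correction $\Phi$ of $p$, the quasi-energy. It is holomorphic off the cuts and continuous at their endpoints, and its two boundary values on each cut add up to a real constant. Our frequencies are the numbers $\Re\Phi(\lambda)$, where $\lambda$ runs through the roots. In the first two theorems $p=z^2$.

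\begin{theorem}\label{t1}
Let $q(t)$ be the solution of \eqref{nls} with initial datum $q_0\in L^2$. There are a continuous action $\theta\mapsto T_\theta$ of a countable product of circles on $\Iso(q_0)$ and a real sequence $\beta$, both depending only on $\Delta_{q_0}$, and there are $u_\pm\in\Iso(q_0)$, with the following properties. The functions
\[
q_\pm(t)=T_{t\beta}u_\pm
\]
solve \eqref{nls} and are Bohr almost periodic with values in $L^2$. If $q_0\in H^k$ for an integer $k\ge0$, then
\begin{equation}\label{rate}
\norm{q(t)-q_\pm(t)}_{H^{k+1}}\le\frac{C}{|t|}\qquad(\pm t\ge1),
\end{equation}
where $C$ depends on $q_0$ and $k$.
\end{theorem}

\begin{theorem}\label{t2}
For $q_0\in L^2$ the following are equivalent.
\begin{enumerate}[label={\rm(\roman*)},noitemsep]
\item The solution $q:\mathbb R\to L^2$ is Bohr almost periodic.
\item $q(t_n)\to q_0$ in $L^2$ for some sequence with $|t_n|\to\infty$.
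\item At every multiple root $\lambda\in\mathbb C_+$,
\begin{equation}\label{crit}
\bigl(\Phi(z)-\Re\Phi(\lambda)\bigr)R_{q_0}(0,z)=O(1)\qquad(z\to\lambda).
\end{equation}
\end{enumerate}
If $\Im\Phi(\lambda)\ne0$ at every multiple root $\lambda\in\mathbb C_+$ where \eqref{crit} fails, then the right side of \eqref{rate} can be replaced by $Ce^{-c|t|}$ with $c>0$.
\end{theorem}

\begin{theorem}\label{t3}
Let $p$ be a real polynomial and $q_0\in C^\infty(\mathbb T)$. Then \eqref{hier} has a unique global smooth solution with datum $q_0$. Theorems~\ref{t1} and~\ref{t2} hold for it, with the function $\Phi$ associated with $p$.
\end{theorem}

\begin{theorem}\label{t4}
Let $\gamma$ solve the vortex filament equation $\partial_t\gamma=\partial_x\gamma\times\partial_x^2\gamma$, starting from a smooth closed curve in $\mathbb R^3$ parametrized by arclength. There are $c\in\mathbb R^3$ and Bohr almost periodic functions $\gamma_\pm:\mathbb R^2\to\mathbb R^3$ such that
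\[
\sup_x|\gamma(x,t)-tc-\gamma_\pm(x,t)|\le\frac C{|t|}\qquad(\pm t\ge1).
\]
\end{theorem}

At a double root, \eqref{crit} says that $M_{q_0}(0,\lambda)=\pm I$ or $\Im\Phi(\lambda)=0$. Hence the convergence is exponential whenever no nonreal root has multiplicity above two. For the constant potential $A>0$ one has
\[
\Delta=\cos\bigl(\pi\sqrt{z^2+A^2}\bigr),\qquad \Phi=z\sqrt{z^2+A^2}-A^2/2 .
\]
The multiple roots in $\mathbb C_+$ are $i\sqrt{A^2-n^2}$ with $1\le n<A$, and at these points $2|\Im\Phi|$ is the growth rate of the modulational instability. We do not address whether the rate $|t|^{-1}$ is attained.

Theorem~\ref{t1} shows that the $\omega$-limit set of every solution is the orbit of a compact abelian group, on which the flow is minimal and uniquely ergodic. By Theorem~\ref{t2} and Poincar\'e recurrence, every invariant Borel probability measure on $L^2$ is carried by almost periodic solutions. This applies to the Gibbs measures of \cite{LRS,B94}. The ergodic invariant measures are exactly the Haar measures on the orbit closures of almost periodic solutions.

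We take two ideas from Zhang's treatment of the defocusing hierarchy \cite{Z1}. The frequencies are read off from boundary values of corrected powers of $z$, and a local Toeplitz operator is attached to each cut. In \cite{Z1} the cuts are real gaps and their phases describe the whole flow. Here the cuts cross the real axis, and their phases describe only $T_{t\beta}$. After the frequencies are subtracted, what remains of the generator is meromorphic, with poles at the nonreal multiple roots. It acts on a finite-dimensional space of jets, and its eigenvalues there are the real numbers $\pm\Im\Phi(\lambda)$. This forces $S_t$ to converge, whatever the multiplicities are.

The closest earlier results are the following. Kappeler, Lohrmann, Topalov, and Zung \cite{KLTZ} constructed Birkhoff coordinates for \eqref{nls} near the zero potential. Kappeler and Topalov \cite{KT} constructed them near isospectral tori with simple periodic spectrum. Both results give almost periodicity on open sets of data without nonreal multiple roots. Schmidt \cite{Schmidt} described isospectral sets by Jacobians of spectral curves of infinite genus. For finite-gap solutions see \cite{MA,Previato}. Ercolani, Forest, and McLaughlin \cite{EFM}, for sine-Gordon, and Li and McLaughlin \cite{LM}, for NLS, identified nonreal double roots as the source of instability and constructed homoclinic orbits from them by B\"acklund transformations. The picture established here is the one suggested by their work. Grinevich and Santini \cite{GS} gave approximate formulas for the recurrence of small perturbations of a plane wave. Our theorems start from an arbitrary solution and include all degenerate spectra.

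Several of our tools are classical. These are the dressing method \cite{ZS79,TU}, Zhou's vanishing lemma \cite{Zhou}, and the Grassmannian description of integrable flows \cite{SW}. Theorem~\ref{t4} also uses the transformations of Hasimoto \cite{Has} and Sym \cite{Sym}.

Section~2 contains the spectral estimates and the construction of $\Phi$. In Section~3 we solve the Toeplitz equations and identify the flows of the hierarchy with dressing transformations. In Section~4 we analyze $S_t$ and prove the four theorems.

\section{Spectral estimates and frequencies}

\subsection{The monodromy matrix}

Write $F^\#(z)=F(\overline z)^*$. A scalar function with $f^\#=f$ is called real-symmetric. We have $\det Y=1$ and $Y^\#Y=I$. Hence $K=i(M-\Delta I)$ satisfies
\[
K^\#=K,\qquad K^2=(1-\Delta^2)I,\qquad \partial_xK=[U,K].
\]
In particular $1-\Delta^2\ge0$ on $\mathbb R$,ja so real roots have even multiplicity.

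\begin{lemma}\label{l1}
There is a continuous map $q\mapsto\kappa_q$ from $L^2$ to $L^2((-\pi,\pi);\mathbb C^{2\times2})$ such that
\begin{equation}\label{PW}
M_q(0,z)=e^{-i\pi zJ}+\int_{-\pi}^\pi\kappa_q(\xi)e^{iz\xi}\,d\xi .
\end{equation}
If $X_0\subset L^2$ is compact, then $X=\bigcup_{q\in X_0}\Iso(q)$ is compact and invariant under translations.
\end{lemma}

\begin{proof}
Since $J$ anticommutes with $P$, the $k$th term of the Picard series for $Y(\pi,z)$ is
\[
\int_{0<\xi_1<\dots<\xi_k<\pi}e^{-izJ(\pi-2\xi_k+2\xi_{k-1}-\cdots)}P(\xi_k)\cdots P(\xi_1)\,d\xi .
\]
The expression in parentheses lies in $[-\pi,\pi]$. Take it as a variable in place of $\xi_k$. By Minkowski's inequality, the term is the Fourier integral of a function of $L^2$ norm at most $C\norm q_2\norm q_1^{k-1}/(k-1)!$. The terms are bounded real multilinear functions of $q$, so \eqref{PW} and the continuity follow.

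For $z=iy$ with $y>0$, write a column of $Y$ as $e^{yx}(f_1,f_2)^T$. Then
\[
f_1=f_1(0)+\int_0^xqf_2\,d\xi,\qquad
f_2=f_2(0)e^{-2yx}-\int_0^xe^{-2y(x-\xi)}\overline qf_1\,d\xi .
\]
The last integral is $O(y^{-1})\norm{f_1}_\infty$ in $L^2(0,\pi)$ and $O(y^{-1/2})\norm{f_1}_\infty$ in $L^\infty(0,\pi)$. For the first column we get $\norm{f_1-1}_\infty=O(y^{-1})$, and then $f_1(\pi)=1-\norm q_2^2/(2y)+o(y^{-1})$. For the second we get $\norm{f_1}_\infty=o(y^{-1/2})$ and $f_2(\pi)=o(y^{-1})$. Therefore
\[
2e^{-\pi y}\Delta_q(iy)=1-\frac{\norm q_2^2}{2y}+o(y^{-1}),
\]
and $\Delta_q$ determines $\norm q_2$.

Let $v_n\in\Iso(q_n)$ with $q_n\to q\in X_0$. Then $\norm{v_n}_2\to\norm q_2$, and along a subsequence $v_n$ converges weakly to some $v$. The matrices $Y_{v_n}(\cdot,z)$ are bounded in $H^1(0,\pi)$, so they converge uniformly to $Y_v(\cdot,z)$. Thus $\Delta_v=\Delta_q$, $\norm v_2=\norm q_2$, and $v_n\to v$ strongly. Translation invariance follows from $M_q(x,z)=M_{q(\cdot+x)}(0,z)$.
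\end{proof}

Put $\varepsilon_n(q)=\sup_{|z-n|\le1/2}\norm{M_q(0,z)-e^{-i\pi zJ}}$. By \eqref{PW}, the mean value inequality and Plancherel's theorem, $q\mapsto(\varepsilon_n(q))$ is continuous from $L^2$ to $\ell^2(\mathbb Z)$. Hence, for $X$ as in Lemma~\ref{l1},
\begin{equation}\label{tail}
\lim_{L\to\infty}\sup_{q\in X}\sum_{|n|>L}\varepsilon_n(q)^2=0 .
\end{equation}

Fix $q_0$ and write $\Delta=\Delta_{q_0}$. By \eqref{PW}, $\Delta=\cos\pi z+o(e^{\pi|\Im z|})$. For a large integer $N$ we thus have
\begin{equation}\label{N1}
\sup\left\{\left|\frac{1-\Delta(z)^2}{\sin^2\pi z}-1\right|:\ |z|\ge N+\tfrac14,\ \operatorname{dist}(z,\mathbb Z)\ge\tfrac1{16}\right\}<\frac12 .
\end{equation}
By Rouch\'e's theorem, each disk $|z-n|<1/16$ with $|n|>N$ contains two roots $c_n\pm ia_n$, where $a_n\ge0$. All other roots lie in $|z|<N+1/4$. For large $|n|$, the real-symmetric function $K_{11}=\sin\pi z+O(\varepsilon_n)$ has a simple real zero near $n$. At a root, $|K_{11}|^2=|K_{12}K_{21}|=O(\varepsilon_n^2)$. It follows that $a_n\le C\varepsilon_n$, so the sequences $(a_n)$ also have uniformly small $\ell^2$ tails on $X$. We enlarge $N$ so that
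\begin{equation}\label{N2}
\sum_{|n|>N}a_n^2<\delta_0,
\end{equation}
where $\delta_0$ is an absolute constant fixed in the proof of Lemma~\ref{l3}.

Let $\lambda_j$, $j\in\mathcal J_0$, be the distinct roots with $\Im\lambda_j\ge0$ and $|\lambda_j|<N+1/4$, and let $m_j$ be their multiplicities. Join $\lambda_j$ to $\overline\lambda_j$ by a simple arc $\sigma_j$ symmetric about $\mathbb R$; for real $\lambda_j$ the arc is a point. Choose the arcs pairwise disjoint. Enclose them in smooth symmetric Jordan domains $D_j$ whose closures are disjoint and lie in $|z|<N+1/4$. For $|n|>N$ put
\[
\lambda_n=c_n+ia_n,\qquad\sigma_n=[\overline\lambda_n,\lambda_n],\qquad D_n=\{|z-n|<1/4\}.
\]
Let $\mathcal J$ be the disjoint union of $\mathcal J_0$ and $\{n:|n|>N\}$. Set
\[
\Gamma_j=\partial D_j,\qquad\Gamma=\bigcup_{j\in\mathcal J}\Gamma_j,\qquad
\Omega=\mathbb C\setminus\bigcup_{j\in\mathcal J}\overline D_j,\qquad
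\Sigma_L=\{|z|=L+\tfrac12\}.
\]
All contours are oriented counterclockwise, and $L>N$ is always an integer. Let $\mathcal J'$ consist of all $|n|>N$ and of the $j\in\mathcal J_0$ with $m_j$ odd. The cuts are the arcs $\sigma_j$ with $j\in\mathcal J'$. For these $j$, let $y_j=\sqrt{(z-\lambda_j)(z-\overline\lambda_j)}$ on $\mathbb C\setminus\sigma_j$, with $y_j\sim z$ at infinity.

For $q\in\Iso(q_0)$ the matrix $R_q$ is meromorphic off the cuts and satisfies $R^2=I$, $R^\#=R$. It has no real poles, since it is a Hermitian involution on $\mathbb R$. From $R=K/\sqrt{1-\Delta^2}$ we read off the following.
\begin{equation}\label{local}
\parbox{0.86\textwidth}{The function $y_jR$ (if $j\in\mathcal J'$) or $R$ (if $j\notin\mathcal J'$) is meromorphic in $D_j$. It is holomorphic unless $\lambda_j$ is nonreal and multiple. In that case its only possible poles are $\lambda_j,\overline\lambda_j$, of order at most $m_j$.}
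\end{equation}

Choose smooth $q^{(\nu)}\to q_0$ in $L^2$. From now on $X$ is the union of $\Iso(q_0)$ and the sets $\Iso(q^{(\nu)})$. We discard finitely many $\nu$, so that \eqref{N1} and \eqref{N2} hold for each $q^{(\nu)}$, all its roots lie in $\bigcup D_j$, and each $D_j$ contains an even number of them. For $q\in X$ the matrix $R_q$ is then holomorphic near $\overline\Omega$ and depends continuously on $q$. Moreover,
\begin{equation}\label{R}
R^2=I,\quad R^\#=R,\quad\partial_xR=[U,R],\quad\sup_{\Gamma_n}\norm{R_q(0,\cdot)-J}\le C\varepsilon_n(q).
\end{equation}
For $|n|>N$, $y_nR_q$ is holomorphic in $D_n$ if $y_n$ is formed from the roots of $q$. The integer $N$ and the contours depend only on $\Delta$, so any point of $\Iso(q_0)$ can play the role of $q_0$.

\subsection{Smooth potentials}

We use the classical conservation laws \cite{ZS72,FT} in the following form. For smooth $q$ and each $k$, the expansion of $\Delta_q(iy)$ at infinity determines an integral $\norm{\partial_x^kq}_2^2+{}$lower order terms. By the Gagliardo--Nirenberg inequality these integrals bound all Sobolev norms. Thus the smooth elements of $\Iso(q)$ form a bounded subset of $C^\infty(\mathbb T)$, and $H^k$ solutions of \eqref{nls} are bounded in $H^k$ uniformly in time.

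\begin{lemma}\label{l2}
Let $q\in X$ range over a bounded subset of $C^\infty(\mathbb T)$. For every $m$, uniformly in $q$ and $x$,
\[
R_q(x,z)=J+\sum_{r=1}^mR_r(x)z^{-r}+O(L^{-m-1})\quad(z\in\Sigma_L),\qquad a_n=O(|n|^{-m}).
\]
\end{lemma}

\begin{proof}
Seek $Q=I+\sum_{r=1}^mQ_rz^{-r}$ with off-diagonal $Q_r$, and a diagonal $\Lambda=\sum_{r=1}^m\Lambda_rz^{-r}$, such that
\[
UQ-\partial_xQ=Q(-izJ+\Lambda)+O(z^{-m}).
\]
At order $z^{-r}$ the diagonal part gives $\Lambda_r=PQ_r$, and the off-diagonal part determines $Q_{r+1}$. All coefficients are differential polynomials in $q,\overline q$, hence periodic. Gronwall's inequality over one period gives
\[
Q^{-1}KQ=s(z)J+O(|z|^{-m}e^{\pi|\Im z|}),\qquad s(z)=\sin\pi z+O(|z|^{-1}e^{\pi|\Im z|}),
\]
with $s$ holomorphic for large $|z|$. On $\Sigma_L$ we have $|s|\ge ce^{\pi|\Im z|}$, so $R=QJQ^{-1}+O(L^{-m})$ there. The coefficients of $QJQ^{-1}$ obey the recursion that defines $\widehat R$, up to order $m-1$. On $D_n$ we have $1-\Delta^2=s^2+O(|n|^{-m})$. Both roots in $D_n$ therefore lie within $O(|n|^{-m/2})$ of the simple zero of $s$. Since $m$ is arbitrary, the lemma follows.
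\end{proof}

\subsection{Frequencies}

Let $j\in\mathcal J'$ and let $f$ be real-symmetric and holomorphic near $\overline D_j$. As in \cite[Section~3.2]{Z1}, put
\[
\bra f_j=\frac1{2\pi i}\oint_{\Gamma_j}\frac{f(\zeta)}{y_j(\zeta)}\,d\zeta,\qquad
H_jf(z)=\frac{y_j(z)}{2\pi i}\oint_{\Gamma_j}\frac{f(\zeta)-\bra f_j}{y_j(\zeta)(\zeta-z)}\,d\zeta\quad(z\notin\overline D_j).
\]
The number $\bra f_j$ is real, and $\bra1_j=1$. The function $H_jf$ is real-symmetric and $O(z^{-1})$ at infinity. Shrinking the contour continues it to $\mathbb C\setminus\sigma_j$. By Cauchy's formula,
\begin{equation}\label{split}
f+H_jf=\bra f_j+y_jg\quad\text{in }D_j\setminus\sigma_j,\qquad g\text{ holomorphic near }\overline D_j .
\end{equation}

Let $z_j=0$ for $j\in\mathcal J_0$ and $z_n=n$ for $|n|>N$. Consider real-symmetric functions $h_j$ that are holomorphic outside $\overline D_j$ and continuous up to $\Gamma_j$. For $\alpha=0,1$, let $\mathcal B_\alpha$ be the real Banach space of sequences $h=(h_j)_{j\in\mathcal J'}$ with finite norm
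\[
\norm h_{\mathcal B_\alpha}=\sum_j\frac{\norm{h_j}_j}{(1+|z_j|)^{\alpha}},\qquad
\norm{h_j}_j=\sup_{z\notin D_j}(1+|z-z_j|)|h_j(z)| .
\]
If $h\in\mathcal B_1$, then $\sum h_j$ converges locally uniformly on $\overline\Omega$. If $h\in\mathcal B_0$, the sum tends to zero uniformly on $\Sigma_L$ as $L\to\infty$.

\begin{lemma}\label{l3}
Let $p$ be a real polynomial, and suppose that $p=z^2$ or that $q_0$ is smooth. The system
\begin{equation}\label{sys}
h_j=H_j\Bigl(p+\sum_{m\ne j}h_m\Bigr),\qquad j\in\mathcal J',
\end{equation}
has a unique solution in $\mathcal B_1$. It lies in $\mathcal B_0$ if $q_0$ is smooth. The function $\Phi=p+\sum_jh_j$ and the numbers $\beta_j=\Re\Phi(\lambda_j)$, $j\in\mathcal J$, satisfy
\begin{equation}\label{Phi}
\Phi=\beta_j+y_jg_j\quad\text{in }D_j\setminus\sigma_j\qquad(j\in\mathcal J'),
\end{equation}
with $g_j$ holomorphic near $\overline D_j$.
\end{lemma}

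\begin{proof}
For $|n|>N$, collapsing the contour shows that $\bra\cdot_n$ is the average over $\sigma_n$ with respect to the arcsine distribution. Since $f-\bra f_n$ has average zero,
\[
H_nf(z)=y_n(z)\bra{\bigl(f(\zeta)-\bra f_n\bigr)\Bigl(\frac1{\zeta-z}-\frac1{c_n-z}\Bigr)}_n .
\]
Consequently
\begin{equation}\label{Hn}
\norm{H_nf}_n\le Ca_n^2\sup_{\sigma_n}|f'| .
\end{equation}
For $m\ne n$, Cauchy's estimate gives $\sup_{\sigma_n}|h_m'|\le C\norm{h_m}_m(1+|n-z_m|)^{-2}$. The constant is absolute when $m\notin\mathcal J_0$.

Write \eqref{sys} as $h=Hp+\mathcal Lh$. The two estimates give
\[
(1+|n|)^{-\alpha}\norm{(\mathcal Lh)_n}_n\le Ca_n^2\norm h_{\mathcal B_\alpha}.
\]
We fix $\delta_0$ so that the block of $\mathcal L$ with both indices outside $\mathcal J_0$ has norm at most $1/2$ for $\alpha=0,1$. Each component of $\mathcal L$ is compact by Montel's theorem, and $\sum a_n^2<\infty$. So $\mathcal L$ is compact on both spaces. By \eqref{Hn}, $Hp\in\mathcal B_1$ for $p=z^2$. By Lemma~\ref{l2}, $Hp\in\mathcal B_0$ for smooth $q_0$. It remains to show that $I-\mathcal L$ is injective on $\mathcal B_1$.

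Suppose that $h=\mathcal Lh$. The components $h_n$ with $|n|>N$ solve an equation that is a contraction in both norms and whose inhomogeneous term lies in $\mathcal B_0$. Hence $h\in\mathcal B_0$, and $\Phi_0=\sum h_j$ tends to zero on $\Sigma_L$. By \eqref{split}, $\Im\Phi_0=\Im(y_jg_j)$ in $D_j$ for $j\in\mathcal J'$. So $|\Im\Phi_0|$ extends continuously to $\mathbb C$. It vanishes at the endpoints of the cuts, and elsewhere it is locally the modulus of a harmonic function. It is therefore subharmonic, and it vanishes identically by the maximum principle. Thus $\Phi_0=0$. Each $h_j$ is the exterior Cauchy projection of $\Phi_0$ on $\Gamma_j$, so $h=0$.

Finally, \eqref{Phi} follows from \eqref{split} and $y_j(\lambda_j)=0$.
\end{proof}

The multiple roots of $q_0$ may split under approximation. For this reason we adjust only the distant corrections.

\begin{lemma}\label{l4}
Let $p=z^2$. For each $\nu$ there are a real-symmetric $\Phi^{(\nu)}$, holomorphic near $\overline\Omega$, and real numbers $\beta_n^{(\nu)}$, $|n|>N$, with the following properties.
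\begin{enumerate}[label={\rm(\alph*)},noitemsep]
\item $\Phi^{(\nu)}-z^2\to0$ uniformly on $\Sigma_L$ as $L\to\infty$.
\item $(\Phi^{(\nu)}-\beta_n^{(\nu)})R_q$ extends holomorphically to $D_n$ for $q\in\Iso(q^{(\nu)})$.
\item As $\nu\to\infty$, $\beta_n^{(\nu)}\to\beta_n$, and $\Phi^{(\nu)}\to\Phi$ uniformly on each $\Gamma_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Keep the functions $h_j$ with $j\in\mathcal J_0\cap\mathcal J'$ from Lemma~\ref{l3}. Solve the equations \eqref{sys} for $|n|>N$, with $H_n$ formed from the roots of $q^{(\nu)}$. This system is a contraction in both norms. Its solution lies in $\mathcal B_0$ because $q^{(\nu)}$ is smooth, which gives (a). Property (b) follows from \eqref{split}. As $\nu\to\infty$, each $H_n$ converges, and the sequences $(a_n)$ have uniformly small $\ell^2$ tails. Hence the operators converge in norm on $\mathcal B_1$, and the inhomogeneous terms converge in $\mathcal B_1$. So do the solutions, which gives (c).
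\end{proof}

\section{Local Toeplitz operators and the flows}

\subsection{The factorization problem}

\begin{definition}
A \emph{phase} is a family $\eta=(\eta_j)_{j\in\mathcal J}$ such that $\eta_j$ is real-symmetric and holomorphic near $\Gamma_j$ for $j\in\mathcal J_0$, and $\eta_n$ is a real constant for $|n|>N$. Phases converge if they converge uniformly on each $\Gamma_j$. A phase is \emph{finite} if only finitely many $\eta_j$ are nonzero. The truncation $\eta^L$ is obtained by setting $\eta_n=0$ for $|n|>L$.
\end{definition}

For a phase $\eta$, $q\in X$ and $x\in\mathbb R$, define
\[
G=e^{i\eta_jR_q(x,z)}\quad\text{on }\Gamma_j\ (j\in\mathcal J_0),\qquad
G=e^{-i\eta_nJ}e^{i\eta_nR_q(x,z)}\quad\text{on }\Gamma_n\ (|n|>N).
\]
Then $\det G=1$ and $G^\#G=I$. On $\Gamma_n$,
\[
G-I=i\sin(\eta_n)\,e^{-i\eta_nJ}(R-J).
\]
By \eqref{tail}, \eqref{R} and the translation invariance of $X$, the map $(\eta,q,x)\mapsto G-I$ is continuous with values in $L^2(\Gamma)\cap C_0(\Gamma)$.

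Let $\mathcal C\varphi(z)=\frac1{2\pi i}\int_\Gamma\frac{\varphi(\zeta)}{\zeta-z}d\zeta$. Subscripts $i$ and $e$ denote boundary values from $\bigcup D_j$ and from $\Omega$. The operators $\mathcal C_i$ and $-\mathcal C_e$ are complementary bounded projections on $L^2(\Gamma)$. Indeed, between two distinct circles the Cauchy kernel is $(n-m)^{-1}+O(|n-m|^{-2})$, and the discrete Hilbert transform is bounded. For $\varphi\in L^2(\Gamma)$, $\mathcal C\varphi\to0$ uniformly on $\Sigma_L$.

\begin{lemma}\label{l5}
There is a unique matrix $Z=I+\mathcal C\varphi$, $\varphi\in L^2(\Gamma)$, with
\[
Z_e=Z_iG\quad\text{on }\Gamma .
\]
It satisfies $\det Z=1$ and $Z^\#Z=I$, and it is $\pi$-periodic in $x$. It depends continuously on $(\eta,q,x)$, locally uniformly in $z\notin\Gamma$.
\end{lemma}

\begin{proof}
With $\mu=Z_i-I$ and $\varphi=(I+\mu)(I-G)$, the problem is equivalent to
\[
\mathcal T_G\mu:=-\mathcal C_e\mu+\mathcal C_i(\mu G)=\mathcal C_i(I-G).
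\]
On the Hardy space of a single $D_j$, the diagonal block of $\mathcal T_G$ is the Toeplitz operator with symbol $G|_{\Gamma_j}$. Multiplication by a function in $C_0(\Gamma)$ commutes with $\mathcal C_i$ modulo compact operators, because the commutator is Hilbert--Schmidt for smooth functions of compact support. Hence $\mathcal T_{G^{-1}}$ inverts $\mathcal T_G$ modulo compact operators. The homotopy $\tau\eta$, $0\le\tau\le1$, shows that the index is zero.

Let $\mathcal T_G\mu=0$ and put $Z_0=\mathcal C(\mu(I-G))$. Then $Z_{0,i}=\mu$ and $Z_{0,e}=Z_{0,i}G$. Since $GG^\#=I$, the product $Z_0Z_0^\#$ has no jump. It is entire and tends to zero on $\Sigma_L$, so it vanishes. On the real line this reads $Z_0Z_0^*=0$. Every component of $\mathbb C\setminus\Gamma$ meets $\mathbb R$, so $Z_0=0$ and $\mu=0$. This is the vanishing argument of \cite{Zhou}.

Thus $\mathcal T_G$ is invertible, which gives existence, uniqueness, periodicity and continuity. The functions $\det Z$ and $ZZ^\#$ are entire and tend to $1$ and $I$ on $\Sigma_L$, so they are constant.
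\end{proof}

We write $Z^\eta_q(x,z)$ for this solution. Since $G$ is holomorphic near each $\Gamma_j$, both $Z_i$ and $Z_e$ continue analytically across it.

\subsection{Finite truncations}

For a finite phase we have $Z=I+Z_1(x)/z+O(z^{-2})$ at infinity. Define
\[
\mathcal D_\eta q=q+2i(Z_1)_{12}.
\]

\begin{lemma}\label{l6}
Let $\eta,\eta'$ be finite phases and $q\in X$. Then $\widetilde q=\mathcal D_\eta q$ lies in $\Iso(q)$, and it is smooth if $q$ is. For $z$ in $\Omega$ or in $D_j$, $j\in\mathcal J_0$,
\begin{equation}\label{dress}
Y_{\widetilde q}(x,z)=Z(x,z)Y_q(x,z)Z(0,z)^{-1},\qquad M_{\widetilde q}=ZM_qZ^{-1}.
\end{equation}
Moreover,
\begin{equation}\label{group}
\mathcal D_{\eta'}\mathcal D_\eta=\mathcal D_{\eta+\eta'},\qquad Z^{\eta+\eta'}_q=Z^{\eta'}_{\widetilde q}Z^\eta_q\quad\text{in }\Omega .
\end{equation}
The curve $u(t)=\mathcal D_{t\eta}q$ and the matrix $Z=Z_q^{t\eta}$ satisfy, for $z\in\Omega$,
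\begin{equation}\label{gen}
\partial_tu=\frac i\pi\int_\Gamma\eta\,(R_u)_{12}\,d\zeta,\qquad
(\partial_tZ)Z^{-1}=-\frac1{2\pi}\int_\Gamma\frac{\eta R_u}{\zeta-z}\,d\zeta .
\end{equation}
\end{lemma}

\begin{proof}
In this proof we multiply $Z$ in $D_n$ on the right by the constant $e^{-i\eta_nJ}$. The jump is then $G=e^{i\eta R}$ on all of $\Gamma$, and $\partial_xG=[U,G]$. The solution depends smoothly on the jump. So $Z$ is locally $H^1$ in $x$, and it is smooth when $q$ is. The matrix
\[
\widetilde U=(\partial_xZ)Z^{-1}+ZUZ^{-1}
\]
has no jump. By Liouville's theorem it equals $-izJ+P(q)+i[J,Z_1]$. Since $Z^\#Z=I$, we have $Z_1^*=-Z_1$, and hence $\widetilde U=-izJ+P(\widetilde q)$. This gives the first formula in \eqref{dress}. The second follows because $Z$ is periodic in $x$. In particular $\Delta_{\widetilde q}=\Delta_q$.

On $\Gamma$ we have $R_{\widetilde q}=Z_iR_qZ_i^{-1}$. The product $Z^{\eta'}_{\widetilde q}Z^\eta_q$ therefore has the jump $e^{i(\eta+\eta')R_q}$, and uniqueness gives \eqref{group}. Finally, for small $\tau$ the solution for the phase $\tau\eta$ is $I-i\tau\,\mathcal C(\eta R)+O(\tau^2)$. Together with \eqref{group} this gives \eqref{gen}.
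\end{proof}

\subsection{Infinitely many contours}

\begin{lemma}\label{l7}
The map $(\eta,q)\mapsto\mathcal D_\eta q$ extends to a continuous map from all phases and all $q\in X$ into $L^2$. The extension satisfies $\mathcal D_\eta q\in\Iso(q)$, \eqref{dress} and \eqref{group}.
\end{lemma}

\begin{proof}
Let $\eta_k\to\eta$ with $\eta_k$ finite, and let $q_k\to q$ in $X$. The potentials $\mathcal D_{\eta_k}q_k$ lie in the compact set $X$. By Lemma~\ref{l5}, every limit point $\widetilde q$ satisfies \eqref{dress} with $Z=Z^\eta_q$. A potential is determined by $Y(\cdot,z)$ for a single $z$. So the limit point is unique and depends only on $(\eta,q)$; we call it $\mathcal D_\eta q$. Now \eqref{dress} holds for all phases, and the same argument applies to arbitrary $\eta_k\to\eta$. This proves continuity. The remaining identities pass to the limit.
\end{proof}

Adding $\pi$ to $\eta_j$ changes $G$ at most by a sign on $\Gamma_j$, and does not change $Z$ in $\Omega$. Constant phases therefore define a continuous action
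\[
T_\theta=\mathcal D_\theta,\qquad\theta\in\Theta=(\mathbb R/\pi\mathbb Z)^{\mathcal J},
\]
of a compact abelian group on $\Iso(q_0)$.

\subsection{The NLS hierarchy}

Let $\eta_\Phi$ be the phase that equals $\Phi$ on $\Gamma_j$ for $j\in\mathcal J_0$, and $\beta_n$ on $\Gamma_n$ for $|n|>N$.

\begin{lemma}\label{l8}
Let $q\in\Iso(q_0)$. If $q_0$ and $q$ are smooth, then $\mathcal D_{t\eta_\Phi}q$ is the unique smooth solution of \eqref{hier} with datum $q$. If $p=z^2$, then for every $q\in\Iso(q_0)$ it is the solution of \eqref{nls} with datum $q$.
\end{lemma}

\begin{proof}
Suppose first that $q_0$ and $q$ are smooth, and write $\eta=\eta_\Phi$. We use only two properties of $\Phi$. The first is that $\Phi-p\to0$ on $\Sigma_L$. The second is that $(\Phi-\beta_n)R$ is holomorphic in $D_n$ for $|n|>N$. For smooth $v\in\Iso(q)$, Cauchy's theorem and Lemma~\ref{l2} give
\begin{equation}\label{field}
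\frac i\pi\int_\Gamma\eta^L(R_v)_{12}\,d\zeta=\frac i\pi\oint_{\Sigma_L}\Phi\,(R_v)_{12}\,d\zeta=\mathcal X_p(v)+o(1)\qquad(L\to\infty).
\end{equation}
Here the term $\Phi-p$ contributes $o(1)$ because $(R_v)_{12}=O(L^{-1})$ on $\Sigma_L$. The error is uniform in $x$ and $v$, since these $v$ form a bounded subset of $C^\infty$.

The curves $u_L(t)=\mathcal D_{t\eta^L}q$ stay in this bounded set. For each $t$ they converge to $u(t)=\mathcal D_{t\eta}q$ in $L^2$, hence in $C^\infty$. Integrating \eqref{gen} in time and using \eqref{field}, we find that $u$ is a smooth solution of \eqref{hier}.

Let $v(t)$ be any smooth solution with datum $q$. The zero curvature equation gives $\partial_tM=[V,M]$, so $v(t)\in\Iso(q)$ and $\partial_tR=[V,R]$. Fix a finite phase $\eta'$ and put $Z=Z^{\eta'}_{v(t)}$. As in Lemma~\ref{l6}, $(\partial_tZ)Z^{-1}+ZVZ^{-1}$ continues from $\Omega$ to an entire function. It thus equals the polynomial part of $-ipZ\widehat RZ^{-1}$. By \eqref{dress} and Lemma~\ref{l2}, this is the matrix $V$ of $\mathcal D_{\eta'}v(t)$. Gauge transformations preserve zero curvature, so $\mathcal D_{\eta'}v(t)$ also solves \eqref{hier}. By \eqref{gen} and \eqref{field},
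\[
\partial_t\bigl(\mathcal D_{-t\eta^L}v(t)\bigr)=o(1)\qquad(L\to\infty)
\]
uniformly. Hence $\mathcal D_{-t\eta}v(t)=q$, which proves uniqueness.

Now let $p=z^2$ and $q_0\in L^2$. By Lemma~\ref{l4}, the argument above applies to $q^{(\nu)}$ with the phase $\eta^{(\nu)}$ formed from $\Phi^{(\nu)}$ and $\beta_n^{(\nu)}$. So $\mathcal D_{t\eta^{(\nu)}}q^{(\nu)}$ solves \eqref{nls}, and $\eta^{(\nu)}\to\eta_\Phi$. Lemma~\ref{l7} and the continuity of the $L^2$ flow give the assertion for $q_0$. Any $q\in\Iso(q_0)$ can replace $q_0$, because $\Phi$ depends only on $\Delta$.
\end{proof}

\section{Long-time behavior}

\subsection{The noncompact factor}

Put $S_t=\mathcal D_{t(\eta_\Phi-\beta)}$. The phase $\eta_\Phi-\beta$ is finite. By Lemmas~\ref{l7} and~\ref{l8}, the solution with datum $q\in\Iso(q_0)$ is
\begin{equation}\label{prod}
T_{t\beta}S_tq=S_tT_{t\beta}q .
\end{equation}
For $j\in\mathcal J_0$ set
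\[
A_j(z)=i\bigl(\Phi(z)-\beta_j\bigr)R_q(0,z),\qquad\rho_j=\Im\Phi(\lambda_j).
\]
Let $\mathcal J_1\subset\mathcal J_0$ label the multiple roots in $\mathbb C_+$, and let $d=\max_{j\in\mathcal J_0}m_j$. By \eqref{local} and \eqref{Phi}, $A_j$ is holomorphic in $D_j$ for $j\notin\mathcal J_1$. For $j\in\mathcal J_1$ it is meromorphic, with poles of order at most $d$ at $\lambda_j,\overline\lambda_j$. Also $A_j^\#=-A_j$, and
\begin{equation}\label{square}
A_j^2=-(\Phi-\beta_j)^2I\ \text{ is holomorphic in }D_j,\qquad A_j^2(\lambda_j)=\rho_j^2I .
\end{equation}
It follows that $e^{tA_j}$ is a combination of $I$ and $A_j$ with holomorphic coefficients. Its poles have order at most $d$ for all $t$.

The jump that defines $S_tq$ is $Y_q(x)e^{tA_j}Y_q(x)^{-1}$ on $\Gamma_j$. If every $A_j$ is holomorphic, the solution is $Z=I$ in $\Omega$, and $S_tq=q$. We may therefore assume that $\mathcal J_1\ne\varnothing$.

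Let $\mathcal O_j$ be the space of germs of holomorphic row vectors $(f_1,f_2)$ at $\lambda_j$, and put
\[
b(z)=\prod_{j\in\mathcal J_1}\Bigl(\frac{z-\lambda_j}{z-\overline\lambda_j}\Bigr)^{d},\qquad
E=\bigoplus_{j\in\mathcal J_1}\mathcal O_j/b^2\mathcal O_j .
\]
Matrices that are holomorphic and invertible near these $\lambda_j$ act on the finite-dimensional space $E$ by right multiplication. Define
\[
W_t=\bigoplus_{j\in\mathcal J_1}\bigl(\mathcal O_j\,be^{tA_j}\bigr)/b^2\mathcal O_j\subset E .
\]
Since $\det(be^{tA_j})=b^2$, each summand has dimension $2d$. Let $\operatorname{Gr}$ be the Grassmannian of subspaces of $E$ of dimension $2d|\mathcal J_1|$, with any Riemannian metric.

\begin{lemma}\label{l9}
There is a smooth map $W\mapsto B_W$ from $\operatorname{Gr}$ to a finite-dimensional space of rational matrices without poles in $\overline{\mathbb C_+}$, and a smooth function $\ell:\operatorname{Gr}\to\mathbb C$, with the following property. For every $q\in\Iso(q_0)$, the matrix $Z$ that defines $S_tq$ equals $b^{-1}B_W$ in $\Omega$, where $W=W_tY_q(x)^{-1}$, and
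\begin{equation}\label{ell}
S_tq(x)=q(x)+\ell\bigl(W_tY_q(x)^{-1}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The restriction of $Z$ to $\Omega$ continues into $D_j$ as $Z_iY_qe^{tA_j}Y_q^{-1}$. So it is rational. Let $B$ be its product with $b$. Then $B$ has no poles in $\overline{\mathbb C_+}$ and is unitary on $\mathbb R$. Also $B(\infty)=I$ and $\det B=b^2$. At $\lambda_j$ we have
\[
\mathcal O_jB=\mathcal O_j\,be^{tA_j}Y_q(x)^{-1}.
\]

Let $\mathcal H$ be the Hardy space of row vectors on $\mathbb C_+$. Taking jets identifies $\mathcal N=\mathcal H\ominus b^2\mathcal H$ with $E$. A function $f\in\mathcal H$ lies in $\mathcal HB$ exactly when $fB^{-1}$ has no poles in $\mathbb C_+$, that is, when its jet lies in $W$. Hence $\mathcal H\ominus\mathcal HB=\mathcal N\ominus W$. Let $(e_a)$ be an orthonormal basis of this space. Its reproducing kernel is
\[
\sum_ae_a(w)^*e_a(z)=\frac i{2\pi}\,\frac{I-B(w)^*B(z)}{z-\overline w}.
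\]
The $e_a$ are rational and vanish at infinity. Put $e_a^\infty=\lim_{w\to\infty}we_a(w)$. Multiplying by $\overline w$ and letting $w\to\infty$ gives
\[
B(z)=I-2\pi i\sum_a(e_a^\infty)^*e_a(z).
\]
The right side is an affine function of the orthogonal projection of $\mathcal N$ onto $\mathcal N\ominus W$. We take it as the definition of $B_W$ for every $W\in\operatorname{Gr}$. Let $\ell(W)$ be $2i$ times the coefficient of $z^{-1}$ in $(B_W)_{12}$ at infinity. Since $b$ is scalar and $b(\infty)=1$, \eqref{ell} follows.
\end{proof}

\begin{lemma}\label{l10}
The limits $W_\pm=\lim_{t\to\pm\infty}W_t$ exist, and
\[
\operatorname{dist}(W_t,W_\pm)=O(|t|^{-1})\qquad(t\to\pm\infty).
\]
The convergence is exponential if $\rho_j\ne0$ whenever $A_j$ has a pole. The preimage in $\mathcal O_j$ of the $j$th summand of $W_\pm$ is invariant under right multiplication by $A_j$.
\end{lemma}

\begin{proof}
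We treat each summand separately. By \eqref{square}, the module $\mathcal M=\mathcal O_j+\mathcal O_jA_j$ is invariant under $A_j$ and $e^{tA_j}$. We have
\[
b^2\mathcal O_j\subset b^2\mathcal M\subset b\mathcal O_j\subset b\mathcal M\subset\mathcal O_j .
\]
So $A_j$ acts linearly on the subquotient $E'=b\mathcal M/b^2\mathcal M$ of $E$. The $j$th summand of $W_t$ is the preimage of $W'e^{tA_j}$, where $W'=b\mathcal O_j/b^2\mathcal M\subset E'$. Taking preimages is a smooth map between Grassmannians.

By \eqref{square}, $A_j^2-\rho_j^2$ is nilpotent on $E'$. Thus the eigenvalues of $A_j$ on $E'$ are real. The Pl\"ucker vector of $W'e^{tA_j}$ is a nonzero finite sum
\[
\sum_{\mu,l}t^le^{\mu t}w_{\mu,l},\qquad\mu\in\mathbb R .
\]
As $t\to+\infty$ or $t\to-\infty$, one term dominates the others by a factor of at least $c|t|$. This proves convergence with the stated rate. The limit is fixed by all $e^{tA_j}$, so it is invariant under $A_j$.

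If $A_j$ has no pole, the summand does not depend on $t$. Suppose that $\rho_j\ne0$. Then $j\notin\mathcal J'$ by \eqref{Phi}, and $\Phi-\beta_j$ is an invertible germ at $\lambda_j$. So $R_q$ acts on $E'$ as an involution, and $-\rho_jR_q$ is the semisimple part of $A_j$. The component of the Pl\"ucker vector of $W'$ with the dominant exponent $\mu$ is the Pl\"ucker vector of
\[
W''=\lim_{t\to\pm\infty}W'e^{-t\rho_jR_q}.
\]
This subspace is invariant under $R_q$ and under multiplication by holomorphic scalar germs. Hence it is invariant under $A_j$, and its Pl\"ucker vector is an eigenvector. No positive power of $t$ therefore accompanies the dominant exponential, and the convergence is exponential.
\end{proof}

\subsection{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}

From now on $A_j$ and $W_t$ are those of $q_0$.

\medskip
\begin{proof}[Proof of Theorem \ref{t1}]
If $\mathcal J_1=\varnothing$, take $u_\pm=q_0$. Otherwise, Lemmas~\ref{l9} and~\ref{l10} show that $S_tq_0$ converges as $t\to\pm\infty$ to
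\[
u_\pm=q_0+\ell\bigl(W_\pm Y_{q_0}^{-1}\bigr)\in\Iso(q_0).
\]
Since $S_\tau$ is continuous, $S_\tau u_\pm=u_\pm$ for all $\tau$. By \eqref{prod}, the solution with datum $u_\pm$ is $T_{t\beta}u_\pm$. It is the composition of a continuous homomorphism $\mathbb R\to\Theta$ with a continuous map $\Theta\to L^2$. Hence it is Bohr almost periodic.

Let $v=T_\theta q_0$ and $Z=Z^\theta_{q_0}$, with all $\theta_j\in[0,\pi]$. By \eqref{dress}, the matrix $A_j$ of $v$ is $Z(0,\cdot)A_jZ(0,\cdot)^{-1}$. As $Z(0,\cdot)$ is holomorphic and invertible in $D_j$, the subspace attached to $v$ is $W_tZ(0,\cdot)^{-1}$. Let $g_\theta(x)\in GL(E)$ be right multiplication by $Z(0,\cdot)^{-1}Y_v(x,\cdot)^{-1}$. Then
\begin{equation}\label{two}
S_tT_\theta q_0=v+\ell(W_tg_\theta),\qquad T_\theta u_\pm=v+\ell(W_\pm g_\theta).
\end{equation}
The second formula is the limit of the first, because $S_t$ commutes with the continuous map $T_\theta$.

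By Lemma~\ref{l5} and compactness, the jets of $Z(0,\cdot)^{\pm1}$ are bounded uniformly in $\theta$. If $v$ is bounded in $H^l$, the equation for $Y_v$ bounds $g_\theta^{\pm1}$ in $H^{l+1}(0,2\pi)$. The function $(W,g)\mapsto\ell(Wg)$ is smooth. So for $W,W'\in\operatorname{Gr}$,
\begin{equation}\label{lip}
\norm{\ell(Wg_\theta)}_{H^{l+1}}\le C,\qquad
\norm{\ell(Wg_\theta)-\ell(W'g_\theta)}_{H^{l+1}}\le C\operatorname{dist}(W,W'),
\end{equation}
with norms taken on $(0,2\pi)$.

Take $\theta=t\beta$, so that the left sides of \eqref{two} are $q(t)$ and $q_\pm(t)$. The potentials $v=T_{t\beta}q_0$ are bounded in $L^2$. If $q_0\in H^k$, then $q(t)$ is bounded in $H^k$. The first formulas in \eqref{two} and \eqref{lip}, with induction on $l$, show that $v$ is bounded in $H^k$ as well. The second formula in \eqref{lip} now gives
\begin{equation}\label{final}
\norm{q(t)-q_\pm(t)}_{H^{k+1}}\le C\operatorname{dist}(W_t,W_\pm).
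\end{equation}
Lemma~\ref{l10} yields \eqref{rate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Condition (iii) says that every $A_j$ is holomorphic at $\lambda_j$, and hence at $\overline\lambda_j$. It implies $S_tq_0=q_0$, and therefore (i). Clearly (i) implies (ii).

Assume (ii), say with $t_n\to+\infty$. By Theorem~\ref{t1}, $q_0$ lies in the compact orbit $\{T_\theta u_+:\theta\in\Theta\}$. Every point of this orbit is fixed by $S_t$. Thus $S_tq_0=q_0$ for all $t$, and $q_0=u_+$. It remains to verify (iii) for $u_+$.

Put $B=B_{W_+}$. Letting $t\to+\infty$ in \eqref{dress} and Lemma~\ref{l9} at $x=0$ gives
\[
M_{u_+}(0,\cdot)=BM_{q_0}(0,\cdot)B^{-1},\qquad\det B=b^2 .
\]
It also shows that $\mathcal O_jB/b^2\mathcal O_j$ is contained in the $j$th summand of $W_+$. Both spaces have dimension $2d$, so they coincide. By Lemma~\ref{l10}, $\mathcal O_jBA_j\subset\mathcal O_jB$. This means that
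\[
BA_jB^{-1}=i(\Phi-\beta_j)R_{u_+}(0,\cdot)
\]
is holomorphic at $\lambda_j$, which is (iii). The last assertion of the theorem follows from \eqref{final} and Lemma~\ref{l10}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Existence and uniqueness are in Lemma~\ref{l8}, which gives \eqref{prod} for all smooth $q\in\Iso(q_0)$. The potentials $S_tq_0$ and $q(t)$ are smooth elements of $\Iso(q_0)$, so they are bounded in $C^\infty$. In particular $u_\pm$ are smooth. The two preceding proofs now apply without change.
\end{proof}

\subsection{Proof of Theorem \ref{t4}}

\begin{proof}[Proof of Theorem \ref{t4}]
By scaling we may assume that the initial curve $\gamma_0$ has length $\pi$. Identify $\mathbb R^3$ with $su(2)$ so that $-iJ$ is a unit vector and $[a,b]=2a\times b$. Lift the tangent vector to a smooth map $F_0:\mathbb T\to SU(2)$ with $\partial_x\gamma_0=F_0^{-1}(-iJ)F_0$. Multiplying $F_0$ on the left by $e^{i\phi(x)J}$, with $\phi$ periodic, we make the diagonal part of $(\partial_xF_0)F_0^{-1}$ equal to a constant $-iz_0J$. After a rigid motion we then have, for some smooth $q_0$,
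\[
F_0=Y_{q_0}(\cdot,z_0),\qquad\gamma_0=Y_{q_0}^{-1}\partial_zY_{q_0}\big|_{z=z_0}.
\]
Both functions are periodic, so $M_{q_0}(0,z)=I+O((z-z_0)^2)$. Take $N>|z_0|$. Then $z_0=\lambda_j$ is a real root with $j\in\mathcal J_0$, and $\Phi$ and $R$ are holomorphic near $\overline D_j$.

Let $q(t)$ solve \eqref{nls}. Let $F$ solve $\partial_xF=UF$ and $\partial_tF=VF$ with $F(0,0,z)=I$. The function $\widehat\gamma=F^{-1}\partial_zF|_{z=z_0}$ is periodic in $x$, because $F(x+\pi)=F(x)M_{q_0}(0,\cdot)$. From $\partial_zU=-iJ$ and $\partial_zV=-2izJ+P$ we obtain
\[
\partial_t\widehat\gamma=2z_0\,\partial_x\widehat\gamma-\tfrac12\,\partial_x\widehat\gamma\times\partial_x^2\widehat\gamma .
\]
Smooth closed solutions of the filament equation are unique \cite{JS}. Hence $\gamma(x,t)=\widehat\gamma(x+4z_0t,-2t)$, and it suffices to prove the assertion for $\widehat\gamma$.

Apply the second formula in \eqref{gen} to the phase $\eta_\Phi^L$, and move the contour to $\Sigma_L$ as in \eqref{field}. In the limit $L\to\infty$, the matrix $Z=Z_{q_0}^{t\eta_\Phi}$ satisfies $\partial_tZ=(V+i\Phi R_{q(t)})Z$ in $\Omega$. Together with \eqref{dress} this gives
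\[
F=ZY_{q_0}\mathcal E,\qquad\mathcal E=e^{-it\Phi(z)R_{q_0}(0,z)}\qquad(z\in\Omega).
\]
Since $F$ is entire, $Z|_\Omega$ continues holomorphically into $D_j$. By \eqref{group} and Lemma~\ref{l9},
\[
Z=b^{-1}B_{W_tg_\theta(x)}\,Z^\theta_{q_0}\quad\text{in }\Omega,\qquad\theta=t\beta,
\]
where the first two factors are absent if $\mathcal J_1=\varnothing$. Let $Z_\pm$ be obtained by replacing $W_t$ with $W_\pm$. It is a continuous function of $(x,\theta)\in\mathbb T\times\Theta$. On a closed curve in $\Omega$ surrounding only $D_j$, Lemma~\ref{l10} gives $Z-Z_\pm=O(|t|^{-1})$ uniformly in $x$. Both functions are holomorphic inside the curve. So the same estimate holds at $z_0$ for them and for their $z$-derivatives.

Write $R=R_{q_0}(0,\cdot)$. Since $\mathcal E=\cos(t\Phi)I-i\sin(t\Phi)R$, at $z=z_0$ we find
\[
\widehat\gamma=-it\Phi'R-i\sin(t\Phi)\,\mathcal E^{-1}\partial_zR
+\mathcal E^{-1}(Z_\pm Y_{q_0})^{-1}\partial_z(Z_\pm Y_{q_0})\,\mathcal E+O(|t|^{-1}).
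\]
The first term is $t$ times a fixed vector in $su(2)$. The next two terms are continuous functions of $(x,t\beta,t\Phi(z_0))$ on the compact group $\mathbb T\times\Theta\times\mathbb R/2\pi\mathbb Z$. They are therefore Bohr almost periodic in $(x,t)$.
\end{proof}

\end{document}
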